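\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\n}{\bm n}
\newcommand{\dK}{\partial K}
\newcommand{\mesh}{\mathcal{T}_h}
\newcommand{\Av}{\mathcal{A}_h}
\newcommand{\hI}{\widehat{\mathcal I}}
\renewcommand{\hat}{\widehat}

\begin{document}
\title{$H^3$-regularity on convex domains and hybrid high-order methods for the biharmonic problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the solution of the clamped biharmonic problem on a bounded convex domain in $\RR^d$ belongs to $H^3$ for every load in $H^{-1}$. The boundary need not be smooth or polytopal, and the constant in the estimate depends on $d$ only. This is the fourth-order counterpart of Kadlec's theorem for the Laplacian, and it cannot be improved in the Sobolev scale. The proof sharpens a weighted inequality of Mayboroda and Maz'ya at a boundary point and integrates it against the curvature measure of the boundary. We deduce $W^{3,p}$-estimates for $1<p\le2$, and $H^2$-regularity for the no-slip Stokes problem on every bounded planar convex domain. We then show that the hybrid high-order (HHO) method of Dong and Ern converges on convex polytopes with order one in $H^2$ and order two in $H^1$, in any dimension and with no assumption on the solution. The constants do not depend on the polytope, so that the estimates extend to polytopal approximations of arbitrary convex domains.
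\end{abstract}

\section{Introduction}

The deflection of a clamped plate and the stream function of a slow planar flow are both governed by the biharmonic problem
\begin{equation}\label{pde}
\Delta^2u=f\quad\text{in }\Omega,\qquad u=\partial_nu=0\quad\text{on }\partial\Omega.
\end{equation}
Here $\Omega$ is a bounded, open, convex subset of $\RR^d$, $d\ge2$, and $f\in H^{-1}(\Omega)$. The energy method gives $u\in H^2_0(\Omega)$. Convergence rates for discretizations of \eqref{pde}, and the duality arguments behind error estimates in weaker norms, require more regularity than that.

Our main goal is to prove that
\begin{equation}\label{goal}
\|\nabla^3u\|_{L^2(\Omega)}\le C_d\,\|f\|_{H^{-1}(\Omega)},
\end{equation}
with two features: (i) nothing is assumed on $\Omega$ besides convexity; (ii) the constant depends only on the dimension. For the Laplacian, the corresponding result goes back to Kadlec \cite{Kadlec}. It follows from one integration by parts, in which the curvature of the boundary appears with a favorable sign. For \eqref{pde}, the same computation only gives $\|\nabla^3u\|\le\|\nabla\Delta u\|$, and $\Delta u$ satisfies no boundary condition.

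Earlier results on nonsmooth domains form three groups; see Table~\ref{tab}. The first group treats convex polygons and polyhedra through their corner and edge singularities \cite{KO,BR,Grisvard,Dauge,MR}. It gives $H^3$-regularity with a constant that is allowed to depend on the polytope, so that one cannot pass to the limit to reach other convex domains. The second group treats Lipschitz domains, where the gain over $H^2$ is limited to half a derivative \cite{AP}. The third group treats general convex domains. Mayboroda and Maz'ya \cite{MM} showed that the Hessian is bounded when the load is smooth, and Kilty and Shen \cite{KS} solved the regularity problem with boundary data in $L^p$ for all $1<p<\infty$. To our knowledge, $H^3$-regularity on a general convex domain has remained open, even for $d=2$, where it amounts to $H^2$-regularity for the no-slip Stokes problem. For the Stokes system with Neumann-type conditions on convex domains, see \cite{Tolksdorf}.

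\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|l|}
\hline
domain & $d$ & load & solution & ref.\\
\hline\hline
convex polygon & $2$ & $H^{-1}$ & $H^3$ & \cite{KO,BR,Grisvard}\\
convex polyhedron & $3$ & $H^{-1}$ & $H^3$ & \cite{Dauge,MR}\\
Lipschitz & $\ge2$ & $H^{s-2}$, $|s|<\frac12$ & $H^{2+s}$ & \cite{AP}\\
convex & $\ge2$ & $C_c^\infty$ & $W^{2,\infty}$ & \cite{MM}\\
\hline\hline
convex & $\ge2$ & $H^{-1}$ & $H^3$ & Theorem~\ref{th:main}\\
\hline
\end{tabular}
\caption{Regularity results for \eqref{pde} on nonsmooth domains.}\label{tab}
\end{table}

Our motivation comes from the HHO methods of Dong and Ern \cite{DE}. Their error analysis assumes $u\in H^{2+s}(\Omega)$ with $s>\frac32$, and they indicate how to lower this to $s>1$. They also observe faster convergence in a weaker norm and attribute it to a duality argument. For $d\le3$, best-approximation and lower-order estimates for methods of this type have since been obtained without the regularity assumption \cite{LT,Tran}; turning such estimates into rates still requires a regularity theorem. Sharp pointwise estimates for finite elements on convex polygons are given in \cite{LLLX}. Convexity guarantees no fixed $s>1$ (Remark~\ref{rem:sharp}). Estimate \eqref{goal} says that it always guarantees $s=1$, and we show that this suffices for the HHO analysis.

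The proof of \eqref{goal} has two parts. Tangential differentiation bounds $\nabla^3u$ by the load and by the Hessian weighted with an averaged curvature. On a nonsmooth domain this second term is as large as the quantity to be estimated and cannot be absorbed. To control it, we use the two weighted identities of \cite{MM}, centered at a boundary point $y$. We extract from them a positive term proportional to the volume between $\Omega$ and its supporting hyperplane at $y$, and we integrate in $y$ against the curvature measure of the boundary. The result is exactly the missing term. The identities are due to \cite{MM}; the volume term and the integration in $y$ are the new ingredients.

The results of this work are as follows:
(i) estimate \eqref{goal} (Theorem~\ref{th:main});
(ii) its version in $L^p$ for $1<p\le2$, which parallels Fromm's theorem for the Laplacian \cite{Fromm};
(iii) $H^2$-regularity for the planar Stokes problem with an absolute constant;
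(iv) HHO error estimates in $H^2$ and $H^1$ that hold uniformly over all convex polytopes, and their extension to curved convex domains.
We do not compute $C_d$, and we make no claim on the Stokes system for $d\ge3$.

Section~\ref{sec:tools} collects notation and tools. Section~\ref{sec:graph} proves the estimate above a convex graph, and Section~\ref{sec:convex} transfers it to bounded convex domains. Section~\ref{sec:hho} contains the HHO analysis.

\section{Model problem and analysis tools}\label{sec:tools}

\subsection{Basic notation and weak formulation}

We write $(\cdot,\cdot)_S$ and $\|\cdot\|_S$ for the inner product and norm of $L^2(S)$, and we set
\[
\|f\|_{-1,S}:=\sup\{\langle f,g\rangle \;|\; g\in H^1_0(S),\ \|\nabla g\|_S\le1\}.
\]
Functions in $H^1_0(S)$ or $H^2_0(S)$ are extended by zero. Open balls in $\RR^d$ and $\RR^{d-1}$ are denoted by $B(x,r)$ and $B'(x',r)$. The solution of \eqref{pde} is the function $u\in H^2_0(\Omega)$ such that
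\begin{equation}\label{weak}
(\nabla^2u,\nabla^2v)_\Omega=\langle f,v\rangle,\qquad\forall v\in H^2_0(\Omega).
\end{equation}
If a smooth function $u$ and its gradient vanish on a smooth part of the boundary, with unit outward normal $\n$, then on that part
\begin{equation}\label{hessbd}
\nabla^2u=(\Delta u)\,\n\otimes\n .
\end{equation}

\subsection{Hardy, Kadlec, and half-sphere inequalities}

We use three classical facts. The one-dimensional Hardy inequalities state that
\begin{equation}\label{hardy1}
g\mapsto\frac1s\int_0^sg(t)\,dt\quad\text{and}\quad g\mapsto\int_s^\infty g(t)\,\frac{dt}t\quad\text{are bounded on }L^2(0,\infty).
\end{equation}
If $\Omega$ is bounded and convex and $\delta:=\operatorname{dist}(\cdot,\partial\Omega)$, then \cite{MMP}
\begin{equation}\label{hardy2}
\|g/\delta\|_\Omega\le2\|\nabla g\|_\Omega,\qquad\forall g\in H^1_0(\Omega).
\end{equation}
Finally, let $S$ be convex, let $v\in C^\infty(\overline S)$ have bounded support and vanish on $\partial S$, and let $\partial S$ be smooth near this support. Then \cite[Sec.~3.1]{Grisvard}
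\begin{equation}\label{kadlec}
\|\nabla^2v\|_S\le\|\Delta v\|_S.
\end{equation}

Let $\Sp$ be the unit sphere of $\RR^d$, with gradient $\nabla_\omega$ and Laplacian $\Delta_\omega$, and let $\Sp_+$ be an open half-sphere. The first Dirichlet eigenvalue of $\Sp_+$ is $d-1$, so that
\begin{equation}\label{eig}
\|\nabla_\omega\psi\|_\Sp^2\ge(d-1)\|\psi\|_\Sp^2\qquad\text{if $\psi\in H^1(\Sp)$ vanishes outside $\Sp_+$.}
\end{equation}
For $\psi\in H^2(\Sp)$, let $\mathcal H\psi$ be the restriction to $\Sp$ of the Hessian of $|x|^2\psi(x/|x|)$, and set
\[
Q(\psi):=\|\Delta_\omega\psi\|_\Sp^2-2d\|\nabla_\omega\psi\|_\Sp^2 .
\]
It is shown in \cite{MM} that $Q\ge0$ on $H^2_0(\Sp_+)$. We need a quantitative version.

\begin{lemma}[Half-sphere inequality]\label{lem:sphere}
There is $C$, depending only on $d$, such that for every $\psi\in H^2(\Sp)$ vanishing outside $\Sp_+$, there is a constant matrix $M$ with $\|\mathcal H\psi-M\|_{\Sp_+}^2\le CQ(\psi)$.
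\end{lemma}

\begin{proof}
The function $\tilde\psi(\omega):=\psi(\omega)+\psi(-\omega)$ belongs to $H^2(\Sp)$ and equals $\psi$ on $\Sp_+$. Its expansion in spherical harmonics $\tilde\psi_l$ contains only even degrees. With $\lambda_l:=l(l+d-2)$, we have
\[
2Q(\psi)=Q(\tilde\psi)=\sum_{l\text{ even}}\lambda_l(\lambda_l-2d)\|\tilde\psi_l\|_\Sp^2\ge\frac12\sum_{l\ge4}\lambda_l^2\|\tilde\psi_l\|_\Sp^2,
\]
because $\lambda_0=0$, $\lambda_2=2d$, and $\lambda_l\ge4d$ for $l\ge4$. Hence $\|\tilde\psi-q\|_{H^2(\Sp)}^2\le CQ(\psi)$ with $q:=\tilde\psi_0+\tilde\psi_2$. Since $q$ is the restriction of a quadratic form, $M:=\mathcal Hq$ is constant.
\end{proof}

\section{Regularity above a convex graph}\label{sec:graph}

Let $\varphi:\RR^{d-1}\to\RR$ be convex with $|\nabla\varphi|\le L$, and set $D:=\{(x',x_d)\;|\;x_d>\varphi(x')\}$. We call $u$ \emph{admissible} if
\begin{itemize}
\item $u\in C^\infty(\overline D)$ has bounded support, and $u$ and $\nabla u$ vanish on $\partial D$;
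\item $\varphi$ is $C^\infty$ in a neighborhood of the projection of $\operatorname{supp}u$ onto $\RR^{d-1}$.
\end{itemize}
Throughout this section, $u$ is admissible and $f:=\Delta^2u$. The extension of $u$ by zero has a Lipschitz gradient. The symbol $C$ denotes a generic constant depending only on $d$ and $L$.

\subsection{Curvature measure and adapted coordinates}

The Hessian of $\varphi$ is a positive semidefinite matrix of measures. Hence $\kappa:=\Delta\varphi$ is a nonnegative measure on $\RR^{d-1}$, and $|\partial_{ij}\varphi|\le\kappa$. Testing with a cutoff function and integrating by parts once gives $\kappa(B'(x',t))\le Ct^{d-2}$. For $s>0$, we define
\begin{equation}\label{defbeta}
\beta(x',s):=\frac{\kappa(B'(x',s))}{s^{d-1}},\qquad
\Phi(x',s):=\int_s^\infty\beta(x',t)\,\frac{dt}t=\frac1{d-1}\int\frac{d\kappa(y')}{\max(s,|x'-y'|)^{d-1}} .
\end{equation}
Then $\beta+\Phi\le C/s$, and $\Phi$ is nonincreasing in $s$.

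We flatten $D$ by a regularized map in the manner of Ne\v{c}as \cite{Necas}. Let $\rho\ge0$ be a smooth radial function with unit integral, supported in $B'(0,1)$, and set
\[
\varphi_s(x'):=\int\rho(z')\varphi(x'-sz')\,dz',\qquad \Psi(x',s):=(x',s+\varphi_s(x')).
\]
Since $\varphi$ is convex and $\rho$ is even, $0\le\partial_s\varphi_s\le L$. Thus $\Psi$ maps the closed half-space $\{s\ge0\}$ onto $\overline D$ and is bi-Lipschitz with constant $C$. We use $(x',s)$ as coordinates on $D$, and we regard $s$, $\beta$, and $\Phi$ as functions on $D$. For $x=\Psi(x',s)$ and $y=(y',\varphi(y'))$, we have
\begin{equation}\label{dist}
C^{-1}\max(s,|x'-y'|)\le|x-y|\le C\max(s,|x'-y'|).
\end{equation}
Differentiation in $x_i$ at fixed $s$ is differentiation along the vector field
\[
X_i:=\bm e_i+\partial_i\varphi_s\,\bm e_d,\qquad 1\le i\le d-1 .
\]
These fields are tangent to $\partial D$. The derivatives of $\partial_i\varphi_s$ in $x'$ and in $s$ are convolutions of the measures $\partial_{ij}\varphi$ with kernels that are supported in $B'(0,s)$ and bounded by $Cs^{1-d}$. Therefore,
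\begin{equation}\label{gradX}
|X_i|\le C,\qquad|\nabla X_i|\le C\beta .
\end{equation}
The analysis involves the two quantities
\[
Y:=\|\beta\,\nabla^2u\|_D,\qquad Z:=\|\nabla^3u\|_D .
\]
On the support of $u$, the function $\beta$ is bounded and $\Phi=O(1+|\log s|)$, since $\varphi$ is smooth there. In particular, $Y$ and $Z$ are finite.

\begin{lemma}[Weighted Hardy inequalities]\label{lem:hardy}
We have
\[
\|\Phi\nabla^2u\|_D+\|s^{-1}\Phi\nabla u\|_D+\|s^{-2}\Phi u\|_D\le C(Y+Z).
\]
\end{lemma}

\begin{proof}
We fix $x'$, omit it from the notation, and set $g:=\nabla^2u$. For $t>s$, we have $|g(s)|\le|g(t)|+\int_s^t|\partial_sg|$. Multiplying by $\beta(t)/t$, integrating in $t$, and using Fubini's theorem gives
\[
\Phi(s)|g(s)|\le\int_s^\infty\beta(t)|g(t)|\frac{dt}t+\int_s^\infty\Phi(t)|\partial_sg(t)|\,dt\le C\int_s^\infty\big(\beta|\nabla^2u|+|\nabla^3u|\big)(t)\,\frac{dt}t .
\]
Moreover, since $u$ and $\nabla u$ vanish at $s=0$ and $\Phi$ is nonincreasing,
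\[
\Phi(s)\big(s^{-1}|\nabla u(s)|+s^{-2}|u(s)|\big)\le\frac Cs\int_0^s\Phi(t)|g(t)|\,dt .
\]
We conclude by applying \eqref{hardy1} to both bounds and integrating in $x'$.
\end{proof}

\subsection{Weighted estimate at a boundary point}

For $y=(y',\varphi(y'))\in\partial D$, we define the multiplier
\begin{equation}\label{mult}
m_y(x):=\frac{(2+\frac1d)\,u(x)-(x-y)\cdot\nabla u(x)}{|x-y|^d}.
\end{equation}

\begin{lemma}[Estimate at a boundary point]\label{lem:point}
Let $c_L:=1/(2+2L)$. For every $y\in\partial D$,
\begin{equation}\label{point}
\int_D\frac{\kappa\big(B'(y',c_L|x-y|)\big)}{|x-y|^{2d-2}}\,|\nabla^2u(x)|^2\,dx\le C\,(f,m_y)_D .
\end{equation}
\end{lemma}

\begin{proof}
We translate $y$ to the origin. Let $\ell\le\varphi$ be a linear function, so that $|\nabla\ell|\le L$. The half-space $H:=\{x_d>\ell(x')\}$ contains $D$, and we set $\Sp_+:=\Sp\cap H$.

(1) Change of variables. Write $x=r\omega$ with $r=e^t$ and $\omega\in\Sp$, and set $u=r^2v(t,\omega)$. Let $\mathcal O$ be the image of $D$ in the cylinder $\RR\times\Sp$. Let $\nabla_c$ and $\Delta_c=\partial_t^2+\Delta_\omega$ be the gradient and the Laplacian of the cylinder. Then $\Delta^2u=r^{-2}\mathcal Pv$, where
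\begin{align*}
\mathcal P&=\big(\Delta_c+(d-2)\partial_t\big)\big(\Delta_c+(d+2)\partial_t+2d\big)\\
&=\Delta_c^2+2d\Delta_c+(d^2-4)\partial_t^2+2d(\Delta_c+d-2)\partial_t .
\end{align*}
Since $dx=r^d\,dt\,d\omega$, we obtain
\begin{equation}\label{cyl}
(f,m_y)_D=\int_{\mathcal O}\mathcal Pv\,\Big(\frac1dv-v_t\Big).
\end{equation}
The function $v$ vanishes for large $t$. Since $u(0)=0$ and $\nabla u(0)=0$, Taylor's formula shows that, as $t\to-\infty$, all derivatives of $v$ are bounded in $\mathcal O$ and all derivatives of $v_t$ are $O(e^t)$. Moreover, $\mathcal Pv=O(e^{2t})$. On $\partial\mathcal O$, both $v$ and $\nabla_cv$ vanish. As in \eqref{hessbd}, the outward normal derivative of $v_t$ therefore equals $n_t\Delta_cv$, where $n_t$ is the $t$-component of the unit outward normal of $\mathcal O$. The change of variables is conformal and $D$ is convex, so that $n_t=x\cdot\n/|x|\ge0$.

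(2) Two identities. The computation in this step is that of \cite{MM}. Let $G_0$ be smooth and nondecreasing, with $G_0=0$ on $(-\infty,0]$ and $G_0=1$ on $[1,\infty)$, and set $G(t):=G_0(t+T)$. Any integral containing both a derivative of $G$ and a $t$-derivative of $v$ is $o(1)$ as $T\to\infty$. So is $\int_{\mathcal O}|\nabla_\omega v|^2G''$, after one integration by parts in $t$. Testing the four terms of $\mathcal P$ with $vG$ gives, up to $o(1)$,
\begin{align*}
\int_{\mathcal O}\Delta_c^2v\,vG&=\int_{\mathcal O}(\Delta_cv)^2G=\int_{\mathcal O}\big((\Delta_\omega v)^2+2|\nabla_\omega v_t|^2+v_{tt}^2\big)G,\\
\int_{\mathcal O}\Delta_cv\,vG&=-\int_{\mathcal O}\big(|\nabla_\omega v|^2+v_t^2\big)G,\qquad\int_{\mathcal O}v_{tt}\,vG=-\int_{\mathcal O}v_t^2G,\\
\int_{\mathcal O}(\Delta_c+d-2)v_t\,vG&=\frac12\int_{\mathcal O}\big(|\nabla_\omega v|^2-(d-2)v^2\big)G' .
\end{align*}
Next we test with $-v_tG$, which vanishes on $\partial\mathcal O$. Green's formula gives, up to $o(1)$,
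\begin{align*}
-\int_{\mathcal O}\Delta_c^2v\,v_tG&=\int_{\partial\mathcal O}(\Delta_cv)^2n_tG-\frac12\int_{\mathcal O}\partial_t\big((\Delta_cv)^2\big)G\\
&=\frac12\int_{\partial\mathcal O}(\Delta_cv)^2n_tG+\frac12\int_{\mathcal O}(\Delta_\omega v)^2G',\\
-\int_{\mathcal O}\Delta_cv\,v_tG&=-\frac12\int_{\mathcal O}|\nabla_\omega v|^2G',\qquad-\int_{\mathcal O}v_{tt}\,v_tG=0,\\
-\int_{\mathcal O}(\Delta_c+d-2)v_t\,v_tG&=\int_{\mathcal O}\big(v_{tt}^2+|\nabla_\omega v_t|^2-(d-2)v_t^2\big)G .
\end{align*}
Adding these relations with their coefficients, we find
\begin{multline}\label{ident}
\int_{\mathcal O}\mathcal Pv\,\Big(\frac1dv-v_t\Big)G=\int_\RR\mathcal E\,G\,dt+\frac12\int_{\partial\mathcal O}(\Delta_cv)^2n_tG\\
+\int_\RR\Big(\frac12Q(v)+\|\nabla_\omega v\|_\Sp^2-(d-2)\|v\|_\Sp^2\Big)G'\,dt+o(1),
\end{multline}
where
\[
\mathcal E(t):=\frac1dQ(v)+\Big(2d+\frac1d\Big)\|v_{tt}\|_\Sp^2+\Big(2d+\frac2d\Big)\|\nabla_\omega v_t\|_\Sp^2-\Big(2d^2-3d+2-\frac4d\Big)\|v_t\|_\Sp^2 .
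\]

(3) Positivity. For each $t$, the functions $v(t,\cdot)\in H^2(\Sp)$ and $v_t(t,\cdot)\in H^1(\Sp)$ vanish outside $\Sp_+$. The boundary integral in \eqref{ident} is nonnegative. The integral containing $G'$ is nonnegative by Lemma~\ref{lem:sphere} and \eqref{eig}. Since
\[
\Big(2d+\frac2d\Big)(d-1)-\Big(2d^2-3d+2-\frac4d\Big)=d+\frac2d>0,
\]
inequality \eqref{eig} also gives
\begin{equation}\label{coer}
Q(v)+\|v_{tt}\|_\Sp^2+\|\nabla_\omega v_t\|_\Sp^2+\|v_t\|_\Sp^2\le C\mathcal E(t).
\end{equation}
Letting $T\to\infty$ in \eqref{ident} and using \eqref{cyl}, we infer that
\begin{equation}\label{Ebound}
\int_\RR\mathcal E(t)\,dt\le(f,m_y)_D .
\end{equation}

(4) The volume term. The difference between $\nabla^2u(r\omega)$ and $\mathcal H(v(t,\cdot))(\omega)$ is bounded by $C(|v_t|+|\nabla_\omega v_t|+|v_{tt}|)$. By Lemma~\ref{lem:sphere} and \eqref{coer}, for almost every $r$ there is a matrix $M(r)$ such that
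\[
\int_{\Sp_+}|\nabla^2u(r\omega)-M(r)|^2\,d\omega\le C\mathcal E(t).
\]
Let $\mu(r)$ be the surface measure of the set $\{\omega\in\Sp_+\;|\;r\omega\notin D\}$. For almost every $r$, we have $\nabla^2u(r\omega)=0$ almost everywhere on this set, whence $\mu(r)|M(r)|^2\le C\mathcal E(t)$. Since $\mu$ is bounded, it follows that $\mu(r)\int_{\Sp_+}|\nabla^2u(r\omega)|^2d\omega\le C\mathcal E(t)$. Together with \eqref{Ebound}, this shows that
\begin{equation}\label{gap}
\int_D\mu(|x|)\,\frac{|\nabla^2u|^2}{|x|^d}\,dx\le C(f,m_y)_D .
\end{equation}

It remains to bound $\mu$ from below. Since $D$ is convex and $0\in\overline D$, the function $\mu$ is nondecreasing. The region $\{|x'|<2c_Lr,\ \ell(x')<x_d\le\varphi(x')\}$ is contained in $(B(0,r)\cap H)\setminus D$. Hence
\[
\int_{B'(0,2c_Lr)}(\varphi-\ell)\,dx'\le\int_0^r\mu(r_1)\,r_1^{d-1}\,dr_1\le r^d\mu(r).
\]
Let $\zeta\ge0$ be a cutoff function equal to one on $B'(0,c_Lr)$, supported in $B'(0,2c_Lr)$, with $|\Delta\zeta|\le Cr^{-2}$. Then
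\[
\kappa(B'(0,c_Lr))\le\int\zeta\,d\kappa=\int(\varphi-\ell)\Delta\zeta\,dx'\le Cr^{d-2}\mu(r).
\]
Inserting this bound into \eqref{gap} proves \eqref{point}.
\end{proof}

\subsection{Bound on the curvature term}

\begin{lemma}[Curvature term]\label{lem:Y}
We have $Y^2\le C\|f\|_{-1,D}\,(Y+Z)$.
\end{lemma}

\begin{proof}
We integrate \eqref{point} with respect to $d\kappa(y')$.

(1) Left-hand side. Fix $x=\Psi(x',s)$. By \eqref{dist}, there is $c>0$, depending only on $d$ and $L$, such that
\[
\int\frac{\kappa(B'(y',c_L|x-y|))}{|x-y|^{2d-2}}\,d\kappa(y')\ge c\,s^{2-2d}\int_{B'(x',s)}\kappa(B'(y',cs))\,d\kappa(y').
\]
We split $B'(x',s)$ into $J\le C$ disjoint Borel sets $U_j$ of diameter less than $cs$. The last integral is then at least $\sum_j\kappa(U_j)^2\ge J^{-1}\kappa(B'(x',s))^2$. So the left-hand side is at least $cJ^{-1}\beta(x',s)^2$. By Tonelli's theorem,
\begin{equation}\label{Ylow}
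Y^2\le C\int(f,m_y)_D\,d\kappa(y').
\end{equation}

(2) Right-hand side. It follows from \eqref{defbeta}, \eqref{dist}, and \eqref{mult} that
\[
\int|m_y|\,d\kappa(y')\le C\Phi\big(s^{-1}|u|+|\nabla u|\big),\qquad
\int|\nabla m_y|\,d\kappa(y')\le C\Phi\big(s^{-2}|u|+s^{-1}|\nabla u|+|\nabla^2u|\big).
\]
The first bound is $O(s\Phi)$ on the support of $u$, and thus tends to zero uniformly as $s\to0$. Consequently, $m:=\int m_y\,d\kappa(y')$ is continuous on $\overline D$, has bounded support, and vanishes on $\partial D$. The second bound and Lemma~\ref{lem:hardy} give $\|\nabla m\|_D\le C(Y+Z)$, so that $m\in H^1_0(D)$. By Fubini's theorem, the integral in \eqref{Ylow} equals $(f,m)_D\le\|f\|_{-1,D}\|\nabla m\|_D$.
\end{proof}

\subsection{Bound on the third derivatives}

\begin{lemma}[Third derivatives]\label{lem:Z}
We have $Z\le C(\|f\|_{-1,D}+Y)$.
\end{lemma}

\begin{proof}
Set $w:=\Delta u$, $\bm T:=\sum_{i<d}X_i\otimes X_i$, and $Z_{\rm t}^2:=\sum_{i<d}\|(X_i\cdot\nabla)\nabla^2u\|_D^2$.

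(1) Tangential derivatives. Let $v$ be a component of $\nabla u$. With summation over repeated indices, we have
\[
\Delta v\,(\bm T:\nabla^2v)-T_{ij}\,\partial_{il}v\,\partial_{jl}v=T_{ij}\big(\partial_l(\partial_lv\,\partial_{ij}v)-\partial_i(\partial_lv\,\partial_{jl}v)\big).
\]
We integrate over $D$ and move the outer derivatives onto $\bm T$. Since $\bm T\n=0$ on $\partial D$, the only boundary term is $(\partial_nv,\bm T:\nabla^2v)_{\partial D}$. Differentiating the identity $v(x',\varphi(x'))=0$ twice gives
\[
\bm T:\nabla^2v=-\Delta\varphi\,\partial_dv=\Delta\varphi\,|n_d|\,\partial_nv\qquad\text{on }\partial D,
\]
so that this boundary term is nonnegative. Summing over the components of $\nabla u$ and using \eqref{gradX}, we obtain
\[
Z_{\rm t}^2\le\sum_{l=1}^d(\partial_lw,\bm T:\nabla^2\partial_lu)_D+CYZ\le(\nabla w,\nabla g)_D+CYZ,\qquad g:=\bm T:\nabla^2u .
\]
The function $g$ is Lipschitz, and it vanishes on $\partial D$ by \eqref{hessbd}. Moreover, $\|\nabla g\|_D\le C(Y+Z)$. Since $\Delta w=f$, we conclude that
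\begin{equation}\label{Zt}
Z_{\rm t}^2\le C\|f\|_{-1,D}(Y+Z)+CYZ .
\end{equation}

(2) Remaining derivatives. For $\varepsilon\in(0,1)$, we define $\tilde w(x',s):=w(x',\varepsilon s)$ in the adapted coordinates. A change of variable in $s$ shows that
\[
\|\nabla\tilde w\|_D^2\le C\varepsilon\|\nabla w\|_D^2+C\varepsilon^{-1}Z_{\rm t}^2 .
\]
Since $w-\tilde w\in H^1_0(D)$, we have $\|\nabla w\|_D^2=(\nabla w,\nabla\tilde w)_D-(f,w-\tilde w)_D$, whence $\|\nabla w\|_D\le C(\|f\|_{-1,D}+\|\nabla\tilde w\|_D)$. We fix $\varepsilon$ small enough to absorb the term in $\|\nabla w\|_D$, and we apply \eqref{kadlec} to the components of $\nabla u$. This gives
\[
Z\le\|\nabla w\|_D\le C(\|f\|_{-1,D}+Z_{\rm t}).
\]
The claim follows from \eqref{Zt} and Young's inequality.
\end{proof}

\begin{theorem}[Convex graph]\label{th:graph}
Every admissible $u$ satisfies $\|\nabla^3u\|_D\le C\|\Delta^2u\|_{-1,D}$, where $C$ depends only on $d$ and $L$.
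\end{theorem}

\begin{proof}
Lemmas~\ref{lem:Y} and \ref{lem:Z} give $Y^2\le C\|f\|_{-1,D}(Y+\|f\|_{-1,D})$. Since $Y$ is finite, $Y\le C\|f\|_{-1,D}$. We conclude by Lemma~\ref{lem:Z}.
\end{proof}

\section{Regularity on arbitrary convex domains}\label{sec:convex}

A fixed partition of unity would now prove \eqref{goal} with a constant depending on the ratio of the diameter of $\Omega$ to its inradius. To remove this dependence, we localize at the scale of the local thickness of $\Omega$. In this section, $C$ depends only on $d$ unless stated otherwise.

\subsection{Local thickness and weighted energy estimate}

Let $\Omega$ be bounded, convex, and of class $C^\infty$. For a parameter $\theta\in(0,\frac14]$, we set
\[
\tau(x):=\max_{y\in\overline\Omega}\big(\theta^{-1}\delta(y)-|x-y|\big),\qquad x\in\RR^d .
\]
This function is $1$-Lipschitz, and $\tau\ge\delta/\theta$ in $\Omega$. It is positive on $\overline\Omega$, as one sees at a boundary point by taking $y$ on the inner normal.

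\begin{lemma}[Local graphs]\label{lem:graphs}
Let $x\in\partial\Omega$ and $a:=\theta\tau(x)$. In suitable Cartesian coordinates centered at $x$, there is a convex function $\varphi$ on $\RR^{d-1}$, with $|\nabla\varphi|\le4/\theta$ and smooth on $B'(0,a/2)$, such that $\Omega$ and $\{x_d>\varphi(x')\}$ coincide in $B(x,a/2)$.
\end{lemma}

\begin{proof}
Let $y$ attain the maximum defining $\tau(x)$, so that $\delta(y)=\theta(\tau(x)+|x-y|)$. We shrink the ball $B(y,\delta(y))$ towards $x$ by the factor $\tau(x)/(\tau(x)+|x-y|)$. By convexity, we obtain a ball $B(y_1,a)\subset\Omega$ with $b:=|y_1-x|\in[a,a/\theta]$. We choose coordinates with $x=0$ and $y_1=b\bm e_d$.

For $|x'|<a$, let $\varphi(x')$ be the lower endpoint of the vertical section of $\Omega$ over $x'$. Then $\varphi$ is convex, $\varphi(0)=0$, and $\varphi\le b$, which implies $\varphi\ge-b$. Hence $\varphi$ is $(4b/a)$-Lipschitz on $B'(0,a/2)$, and it is smooth there because $\partial\Omega$ is. A point of $B(0,a/2)$ has height less than $b$, so that it belongs to $\Omega$ if and only if it lies above the graph. Finally, we extend $\varphi$ from $B'(0,a/2)$ to $\RR^{d-1}$ as the supremum of its tangent planes.
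\end{proof}

\begin{lemma}[Weighted energy estimate]\label{lem:energy}
There is $\theta$, depending only on $d$, such that the solution of \eqref{weak} satisfies $\sum_{j=0}^2\|\tau^{j-3}\nabla^ju\|_\Omega\le C\|f\|_{-1,\Omega}$.
\end{lemma}

\begin{proof}
Since $\tau$ is $1$-Lipschitz, Whitney's regularization \cite[Chap.~VI]{Stein} provides a smooth function $\sigma$ on $\{\tau>0\}$ with $C^{-1}\tau\le\sigma\le C\tau$ and $|\nabla\sigma|+\tau|\nabla^2\sigma|\le C$, where $C$ is independent of $\theta$. Set $U:=u/\sigma\in H^2_0(\Omega)$ and $N:=\|\nabla^2U\|_\Omega$. By \eqref{hardy2}, we have $\|g/\tau\|_\Omega\le2\theta\|\nabla g\|_\Omega$ for all $g\in H^1_0(\Omega)$. Applying this to $\nabla U$ and to $U/\tau$ gives
\[
\|\tau^{-1}\nabla U\|_\Omega+\|\tau^{-2}U\|_\Omega\le4\theta N .
\]
Thus $\sigma^{-1}\nabla^2(\sigma U)$ and $\sigma\nabla^2(U/\sigma)$ both differ from $\nabla^2U$ by at most $C\theta N$ in $L^2(\Omega)$. Testing \eqref{weak} with $U/\sigma$ yields
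\[
(1-C\theta)N^2\le\|f\|_{-1,\Omega}\|\nabla(U/\sigma)\|_\Omega\le C\|f\|_{-1,\Omega}N .
\]
We fix $\theta$ so that the left-hand side is at least $\frac12N^2$. The claim follows by writing $u=\sigma U$.
\end{proof}

\subsection{Main estimate}

\begin{theorem}[$H^3$-regularity]\label{th:main}
For every $d\ge2$, there is a constant $C_d$ with the following property. For every bounded, open, convex set $\Omega\subset\RR^d$ and every $f\in H^{-1}(\Omega)$, the solution of \eqref{weak} belongs to $H^3(\Omega)$, and
\begin{equation}\label{main}
\|\nabla^3u\|_\Omega\le C_d\|f\|_{-1,\Omega}.
\end{equation}
\end{theorem}

\begin{proof}
(1) Smooth data. Let $\Omega$ be of class $C^\infty$ and let $f\in C^\infty(\overline\Omega)$, so that $u\in C^\infty(\overline\Omega)$. We write $f=\operatorname{div}F$ with $\|F\|_\Omega=\|f\|_{-1,\Omega}$, and we take $\theta$ from Lemma~\ref{lem:energy}. Since $\tau$ is $1$-Lipschitz, Vitali's lemma provides a cover of $\overline\Omega$ by balls $B_i:=B(x_i,r_i)$, with $x_i\in\overline\Omega$ and $r_i:=\theta\tau(x_i)/20$, such that the doubled balls $2B_i$ have overlap at most $C$. Let $\chi_i\in C_c^\infty(2B_i)$ equal one on $B_i$, with $|\nabla^j\chi_i|\le Cr_i^{-j}$ for $j\le4$.

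If $2B_i\subset\Omega$, let $D_i$ be a half-space containing $2B_i$ and tangent to it. Otherwise, $2B_i$ contains a point $x\in\partial\Omega$, and $2B_i\subset B(x,4r_i)\subset B(x,\theta\tau(x)/4)$. In this case, let $D_i$ be the graph domain given by Lemma~\ref{lem:graphs} at $x$. In both cases, $\Omega$ and $D_i$ coincide in $2B_i$, and $\chi_iu$ is admissible in $D_i$ with $L=4/\theta$.

Let $g\in H^1_0(D_i)$. Since $g$ vanishes on a fixed fraction of $4B_i$, the Poincar\'e inequality gives $\|g\|_{2B_i}\le Cr_i\|\nabla g\|_{D_i}$. The difference $\Delta^2(\chi_iu)-\chi_if$ is a sum of products of derivatives of $\chi_i$ of order $4-j$ with derivatives of $u$ of order $j\le3$. We test with $g$ and integrate by parts once in $\chi_i\operatorname{div}F$ and in the terms with $j=3$. This gives
\begin{equation}\label{cut}
\|\Delta^2(\chi_iu)\|_{-1,D_i}\le C\Big(\|F\|_{\Omega\cap2B_i}+\sum_{j=0}^2r_i^{j-3}\|\nabla^ju\|_{\Omega\cap2B_i}\Big).
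\end{equation}
By Theorem~\ref{th:graph}, the right-hand side also bounds $\|\nabla^3u\|_{\Omega\cap B_i}$. On $2B_i$, the function $\tau$ is comparable to $r_i$. Squaring, summing over $i$, and invoking Lemma~\ref{lem:energy} proves \eqref{main}.

(2) General case. Since $C_c^\infty(\Omega)$ is dense in $H^{-1}(\Omega)$, it suffices to consider $f\in C_c^\infty(\Omega)$. Let $\Omega_n\subset\Omega$ be smooth convex domains that eventually contain every compact subset of $\Omega$, and let $u_n$ solve \eqref{weak} in $\Omega_n$. Then $u_n$ is the best approximation of $u$ from $H^2_0(\Omega_n)$ in the energy norm, so that $u_n\to u$ in $H^2_0(\Omega)$. Step (1) gives $\|\nabla^3u_n\|_{\Omega_n}\le C_d\|f\|_{-1,\Omega}$. We conclude by weak lower semicontinuity on compact subsets of $\Omega$.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
Consider a convex polygon with an angle $\vartheta$ close to $\pi$. The equation $\sin(z\vartheta)+z\sin\vartheta=0$ has a root $z>1$ that tends to $1$ as $\vartheta\uparrow\pi$. There is a biharmonic function, homogeneous of degree $1+z$, that is clamped on the two sides of the corner \cite{BR}. After multiplication by a cutoff function, it solves \eqref{pde} with a smooth load. It belongs neither to $H^{2+z}$ nor to $W^{3,p}$ when $p(2-z)\ge2$. Hence no space $H^{2+s}$ with $s>1$, and no space $W^{3,p}$ with $p>2$, can replace $H^3$ in Theorem~\ref{th:main}.
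\end{remark}

\subsection{The Stokes problem and $L^p$-estimates}

\begin{corollary}[Planar Stokes problem]
Let $\Omega\subset\RR^2$ be bounded, open, and convex, and let $\bm g\in L^2(\Omega)^2$. The solution $(\bm v,\pi)\in H^1_0(\Omega)^2\times L^2(\Omega)/\RR$ of $-\Delta\bm v+\nabla\pi=\bm g$, $\operatorname{div}\bm v=0$ satisfies $\|\nabla^2\bm v\|_\Omega+\|\nabla\pi\|_\Omega\le C\|\bm g\|_\Omega$ with an absolute constant $C$.
\end{corollary}

\begin{proof}
Since $\Omega$ is simply connected, $\bm v=(\partial_2u,-\partial_1u)$ for some $u\in H^2_0(\Omega)$, and $\Delta^2u=\partial_1g_2-\partial_2g_1$. Theorem~\ref{th:main} bounds $\nabla^2\bm v$, and the momentum equation then bounds $\nabla\pi$.
\end{proof}

\begin{corollary}[$W^{3,p}$-estimate]
Let $\Omega$ be as in Theorem~\ref{th:main} and let $1<p\le2$. For all $F\in L^2(\Omega)^d$, the solution of \eqref{weak} with $f=\operatorname{div}F$ satisfies $\|\nabla^3u\|_{L^p(\Omega)}\le C\|F\|_{L^p(\Omega)}$, where $C$ depends only on $\Omega$ and $p$.
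\end{corollary}

\begin{proof}
In this proof, $C$ may depend on $\Omega$. We use the following result \cite[Thm.~1.1]{MM}. Let $x_0\in\partial\Omega$ and $0<R<\operatorname{diam}(\Omega)/10$, and let $z\in H^2_0(\Omega)$ satisfy $\Delta^2z\in C_c^\infty(\Omega\setminus B(x_0,10R))$. Then, on $\Omega\cap B(x_0,R/5)$, $|\nabla^2z|$ is at most $CR^{-2}$ times the quadratic mean of $z$ over $\Omega\cap\{R/2\le|x-x_0|\le5R\}$. By the Poincar\'e inequality, this is at most $CR^{-d/2}\|\nabla^2z\|_\Omega$.

By Theorem~\ref{th:main}, the map $F\mapsto 1_\Omega\nabla^3u$ is bounded on $L^2(\RR^d)$. Owing to the Calder\'on--Zygmund decomposition and Marcinkiewicz interpolation \cite[Chap.~II]{Stein}, it suffices to prove that
\begin{equation}\label{horm}
\|\nabla^3u\|_{L^1(\Omega\setminus B(y,40r))}\le C\|F\|_{L^1(\RR^d)}
\end{equation}
whenever $F$ has zero mean and is supported in a ball $B(y,r)$ that meets $\Omega$.

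Let $R\ge40r$, and let $B$ be a ball of radius $R/8$ that meets $\Omega$ and is centered in the shell $\{R\le|x-y|<2R\}$. Then $u$ is biharmonic in $\Omega\cap4B$, and
\[
\|\nabla^3u\|_{\Omega\cap B}\le CR^{-1}\|\nabla^2u\|_{\Omega\cap4B}.
\]
If $2B\subset\Omega$, this is the interior estimate. Otherwise, it follows from Theorem~\ref{th:main} applied to a cutoff of $u$, as in \eqref{cut}, and from the Poincar\'e inequality on $4B$.

Next, let $M\in C_c^\infty(\Omega\cap4B)^{d\times d}$ with $\|M\|_\Omega\le1$, and let $z\in H^2_0(\Omega)$ solve $\Delta^2z=\operatorname{div}\operatorname{div}M$. Then $\|\nabla^2z\|_\Omega\le1$. The result quoted above, used at a radius comparable to $R$, and the interior estimate give $|\nabla^2z|\le CR^{-d/2}$ on $\Omega\cap B(y,r)$. The extension of $\nabla z$ by zero is thus Lipschitz on $B(y,r)$ with this constant. Since $F$ has zero mean,
\[
(\nabla^2u,M)_\Omega=(\nabla^2u,\nabla^2z)_\Omega=-(F,\nabla z)_{\RR^d}\le CrR^{-d/2}\|F\|_{L^1(\RR^d)} .
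\]
Taking the supremum over $M$, we obtain $\|\nabla^3u\|_{L^1(\Omega\cap B)}\le C(r/R)\|F\|_{L^1(\RR^d)}$. Each shell is covered by a bounded number of such balls. Summing over dyadic values of $R$ proves \eqref{horm}.
\end{proof}

\section{HHO method and error analysis}\label{sec:hho}

Let $\Omega$ be a convex polytope and let $f\in L^2(\Omega)$. Let $\mesh$ be a polytopal mesh of $\Omega$ from a shape-regular sequence, in the sense used in \cite[Sec.~2.2]{DE}. In particular, $\mesh$ has a matching shape-regular simplicial submesh. We denote by $h_K$ the diameter of a cell $K$, by $h$ the largest $h_K$, and by $\nabla_h$ the cellwise gradient. In this section, $C$ depends only on $d$, the degree $k\ge0$, and the shape-regularity parameter. It does not depend on $\Omega$.

\subsection{Reconstruction, stabilization, and discrete problem}

We recall the method of \cite[Sec.~5]{DE}. A discrete function $\hat v$ consists of a polynomial $v_K\in\PP^{k+2}(K)$ in each cell, and of polynomials $v_F\in\PP^{k+2}(F)$ and $\gamma_F\in\PP^k(F)$ on each face $F$. The latter two approximate the trace and the derivative along a fixed unit normal $\n_F$. We write $v_{\mesh}$ for the piecewise polynomial with values $v_K$. The space $\hat V_{h0}$ consists of those $\hat v$ whose components on boundary faces vanish. On each face, we define the single-valued vector field $\bm g(\hat v):=\gamma_F\n_F+\nabla_tv_F$, where $\nabla_t$ is the tangential gradient.

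The reconstruction $R_K\hat v\in\PP^{k+2}(K)$ has the same moments as $v_K$ against $\PP^1(K)$ and satisfies, for all $q\in\PP^{k+2}(K)$,
\begin{equation}\label{rec}
(\nabla^2R_K\hat v,\nabla^2q)_K=(\nabla^2v_K,\nabla^2q)_K+(v_K-v_F,\partial_n\Delta q)_{\dK}+(\bm g(\hat v)-\nabla v_K,\nabla^2q\,\n_K)_{\dK}.
\end{equation}
Let $\Pi$ denote $L^2$-orthogonal projections. The symmetric bilinear forms $S_{\dK}$ and $a_K$ are defined by
\begin{align*}
S_{\dK}(\hat v,\hat v)&:=h_K^{-3}\|v_F-v_K\|_{\dK}^2+h_K^{-1}\|\gamma_F-\Pi_F^k(\n_F\cdot\nabla v_K)\|_{\dK}^2,\\
a_K(\hat v,\hat v)&:=\|\nabla^2R_K\hat v\|_K^2+S_{\dK}(\hat v,\hat v).
\end{align*}
We set $a_h:=\sum_Ka_K$, $|\hat v|_K^2:=a_K(\hat v,\hat v)$, and $\|\hat v\|_h^2:=a_h(\hat v,\hat v)$. The discrete solution $\hat u\in\hat V_{h0}$ is such that
\begin{equation}\label{disc}
a_h(\hat u,\hat v)=(f,v_{\mesh})_\Omega,\qquad\forall\hat v\in\hat V_{h0}.
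\end{equation}
The reduction of a function $v\in H^2$ is $\hI v:=\big(\Pi_K^{k+2}v,\Pi_F^{k+2}v,\Pi_F^k(\n_F\cdot\nabla v)\big)$.

It is shown in \cite[Secs.~4 and 5]{DE} that \eqref{disc} is well-posed, that $R_K\hI q=q$ and $S_{\dK}(\hI q,\cdot)=0$ for all $q\in\PP^{k+2}(K)$, and, up to an inverse inequality on the faces, that
\begin{equation}\label{stab}
\|\nabla^2v_K\|_K+h_K^{-\frac32}\|v_F-v_K\|_{\dK}+h_K^{-\frac12}\|\bm g(\hat v)-\nabla v_K\|_{\dK}\le C|\hat v|_K,\qquad|\hI v|_K\le C\|\nabla^2v\|_K .
\end{equation}

\subsection{Bound on the consistency error}

Let $\Av\hat v\in H^1_0(\Omega)$ be obtained from $v_{\mesh}$ by averaging at the Lagrange nodes of degree $k+2$ of the submesh, with zero values on $\partial\Omega$. The usual bound of the averaging error by the jumps \cite{EG} and \eqref{stab} give
\begin{equation}\label{avg}
\|v_{\mesh}-\Av\hat v\|_\Omega+h\|\nabla_h(v_{\mesh}-\Av\hat v)\|_\Omega\le Ch^2\|\hat v\|_h,\qquad\forall\hat v\in\hat V_{h0}.
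\end{equation}
Passing through an $H^1_0$-conforming function in order to work with $H^3$-regularity is an idea from the analysis of the Morley element \cite{AB,Shi}. For $v\in H^3(\Omega)$, we set
\[
\eta_K(v):=\min_{q\in\PP^{k+2}(K)}\big(\|\nabla^2(v-q)\|_K+h_K\|\nabla^3(v-q)\|_K\big),\qquad\eta(v)^2:=\sum_K\eta_K(v)^2 .
\]
Then $\eta(v)\le Ch\|\nabla^3v\|_\Omega$. Moreover,
\begin{equation}\label{app}
\|\nabla^2(v-R_K\hI v)\|_K+h_K^{\frac12}\|\nabla^2(v-R_K\hI v)\|_{\dK}+S_{\dK}(\hI v,\hI v)^{\frac12}+h_K^{-\frac12}\|\nabla_t(v-\Pi_F^{k+2}v)\|_{\dK}\le C\eta_K(v).
\end{equation}
Indeed, each term on the left-hand side vanishes on $\PP^{k+2}(K)$, and it is bounded by $C(\|\nabla^2v\|_K+h_K\|\nabla^3v\|_K)$ owing to \eqref{stab} and the trace, inverse, and Poincar\'e inequalities.

\begin{lemma}[Consistency]\label{lem:cons}
For all $v,z\in H^3(\Omega)\cap H^2_0(\Omega)$ and all $\hat w\in\hat V_{h0}$,
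\begin{align}
|a_h(\hI z,\hat w)+(\nabla\Delta z,\nabla\Av\hat w)_\Omega|&\le Ch\|\nabla^3z\|_\Omega\|\hat w\|_h,\label{cons1}\\
|a_h(\hI v,\hI z)-(\nabla^2v,\nabla^2z)_\Omega|&\le C\eta(v)\eta(z).\label{cons2}
\end{align}
\end{lemma}

\begin{proof}
(1) In each cell, we choose $q\in\PP^2(K)$ such that
\[
\|\nabla^2(z-q)\|_K+h_K^{\frac12}\|\nabla^2(z-q)\|_{\dK}\le Ch_K\|\nabla^3z\|_K .
\]
We replace $z$ by $q$ in $a_K(\hI z,\hat w)$, apply \eqref{rec} with $\partial_n\Delta q=0$, and replace $q$ by $z$ again. By \eqref{stab}, the two replacements cost at most $Ch_K\|\nabla^3z\|_K|\hat w|_K$. Up to this error, $a_K(\hI z,\hat w)$ equals
\[
(\nabla^2w_K,\nabla^2z)_K+(\bm g(\hat w)-\nabla w_K,\nabla^2z\,\n_K)_{\dK}=-(\nabla\Delta z,\nabla w_K)_K+(\bm g(\hat w),\nabla^2z\,\n_K)_{\dK}.
\]
The last terms sum to zero over the mesh, because $\bm g(\hat w)$ and $\nabla^2z$ are single-valued and $\bm g(\hat w)$ vanishes on $\partial\Omega$. Then \eqref{cons1} follows from \eqref{avg}.

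(2) Set $p_v:=R_K\hI v$ and $p_z:=R_K\hI z$. Then $a_K(\hI v,\hI z)-(\nabla^2v,\nabla^2z)_K$ equals
\[
(\nabla^2(p_v-v),\nabla^2p_z)_K+(\nabla^2(p_z-z),\nabla^2p_v)_K-(\nabla^2(p_v-v),\nabla^2(p_z-z))_K+S_{\dK}(\hI v,\hI z).
\]
The last two terms are bounded by \eqref{app}. For the first one, we integrate by parts in \eqref{rec} and use the orthogonality of the projections defining $\hI v$. This gives
\[
(\nabla^2(p_v-v),\nabla^2p_z)_K=(\nabla_t(\Pi_F^{k+2}v-v),\nabla^2p_z\,\n_K)_{\dK}.
\]
The field $\nabla_t(\Pi_F^{k+2}v-v)$ is single-valued and vanishes on $\partial\Omega$. After summation over the mesh, we may therefore replace $\nabla^2p_z$ by $\nabla^2(p_z-z)$ and apply \eqref{app}. The second term is treated in the same way.
\end{proof}

\subsection{Error estimates}

We write $R_h\hat u$ for the piecewise polynomial with values $R_K\hat u$, and $\Pi_hf$ for the cellwise projection of $f$ onto $\PP^{k+2}$.

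\begin{theorem}[$H^2$- and $H^1$-error estimates]\label{th:hho}
For every convex polytope $\Omega\subset\RR^d$ and every $f\in L^2(\Omega)$,
\begin{align}
\|\hI u-\hat u\|_h+\|\nabla_h^2(u-R_h\hat u)\|_\Omega&\le Ch\big(\|f\|_{-1,\Omega}+h\|f\|_\Omega\big),\label{err2}\\
\|\nabla_h(u-u_{\mesh})\|_\Omega&\le Ch\big(\|\hI u-\hat u\|_h+\eta(u)+h^2\|f-\Pi_hf\|_\Omega\big).\label{err1}
\end{align}
In particular, $\|\nabla_h(u-u_{\mesh})\|_\Omega\le Ch^2(\|f\|_{-1,\Omega}+h\|f\|_\Omega)$.
\end{theorem}

\begin{proof}
(1) Set $\hat e:=\hI u-\hat u\in\hat V_{h0}$. By Theorem~\ref{th:main}, $u\in H^3(\Omega)$, so that $(f,g)_\Omega=-(\nabla\Delta u,\nabla g)_\Omega$ for all $g\in H^1_0(\Omega)$. Hence
\[
\|\hat e\|_h^2=a_h(\hI u,\hat e)+(\nabla\Delta u,\nabla\Av\hat e)_\Omega+(f,\Av\hat e-e_{\mesh})_\Omega .
\]
The bound on $\|\hat e\|_h$ follows from \eqref{cons1}, \eqref{avg}, and \eqref{main}. The triangle inequality and \eqref{app} complete the proof of \eqref{err2}.

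(2) Let $z\in H^2_0(\Omega)$ solve $\Delta^2z=-\Delta\Av\hat e$. By Theorem~\ref{th:main}, $\|\nabla^3z\|_\Omega\le C\|\nabla\Av\hat e\|_\Omega$. Using \eqref{cons1}, we obtain
\[
\|\nabla\Av\hat e\|_\Omega^2=-(\nabla\Delta z,\nabla\Av\hat e)_\Omega\le a_h(\hI z,\hat e)+Ch\|\nabla^3z\|_\Omega\|\hat e\|_h .
\]
Moreover, \eqref{weak} and \eqref{disc} give
\[
a_h(\hI z,\hat e)=a_h(\hI u,\hI z)-(\nabla^2u,\nabla^2z)_\Omega+(f-\Pi_hf,z-\Pi_hz)_\Omega .
\]
By \eqref{cons2}, this is at most $Ch\|\nabla^3z\|_\Omega(\eta(u)+h^2\|f-\Pi_hf\|_\Omega)$. Thus $\|\nabla\Av\hat e\|_\Omega$ is bounded by the right-hand side of \eqref{err1}. We conclude with \eqref{avg} and the bound $\|\nabla_h(u-\Pi_hu)\|_\Omega\le Ch\,\eta(u)$.
\end{proof}

\begin{remark}[Higher rates]
If $k\ge1$ and $u\in H^{k+3}(\Omega)$, the analysis in \cite{DE} gives $\|\hI u-\hat u\|_h\le Ch^{k+1}|u|_{H^{k+3}(\Omega)}$. Then \eqref{err1} yields $\|\nabla_h(u-u_{\mesh})\|_\Omega\le Ch^{k+2}|u|_{H^{k+3}(\Omega)}$, with no hypothesis on the dual problem.
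\end{remark}

Since the constants in Theorem~\ref{th:hho} do not depend on the polytope, the polytope may change with the mesh.

\begin{corollary}[General convex domains]
Let $\Omega$ be any bounded, open, convex set containing the origin, with diameter $\ell_\Omega$, and let $f\in L^2(\Omega)$. Let $\Omega_h$ be a convex polytope with $(1-\varepsilon)\Omega\subset\Omega_h\subset\Omega$ for some $\varepsilon\in[0,\frac12]$, and let $\hat u$ solve \eqref{disc} on a mesh of $\Omega_h$. Then
\begin{align*}
\|\nabla_h^2(u-R_h\hat u)\|_{\Omega_h}&\le C\big((h+\varepsilon^{\frac12}\ell_\Omega)\|f\|_{-1,\Omega}+h^2\|f\|_\Omega\big),\\
\|\nabla_h(u-u_{\mesh})\|_{\Omega_h}&\le C\big((h^2+\varepsilon\ell_\Omega^2)\|f\|_{-1,\Omega}+h^3\|f\|_\Omega\big).
\end{align*}
\end{corollary}

\begin{proof}
Let $u'$ solve \eqref{weak} in $\Omega_h$. By Theorem~\ref{th:hho}, it suffices to estimate $u-u'$. Set $\lambda:=1-\varepsilon$ and $u_\lambda(x):=u(x/\lambda)$, so that $u_\lambda\in H^2_0(\Omega_h)$. Since $u'$ is the best approximation of $u$ from this space,
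\[
\|\nabla^2(u-u')\|_\Omega^2\le\|\nabla^2(u-u_\lambda)\|_\Omega^2=(\lambda^{d-4}-1)\|\nabla^2u\|_\Omega^2+2\langle f,u-u_\lambda\rangle\le C\varepsilon\ell_\Omega^2\|f\|_{-1,\Omega}^2 .
\]
Here we used $\|\nabla(u-u_\lambda)\|_\Omega\le C\varepsilon\ell_\Omega\|\nabla^2u\|_\Omega$ and $\|\nabla^2u\|_\Omega\le\ell_\Omega\|f\|_{-1,\Omega}$. This bound holds for every load in $H^{-1}(\Omega)$. Let $z$ and $z'$ be the solutions in $\Omega$ and $\Omega_h$ for the load $-\Delta(u-u')$. By Galerkin orthogonality,
\[
\|\nabla(u-u')\|_\Omega^2=(\nabla^2(z-z'),\nabla^2(u-u'))_\Omega\le C\varepsilon\ell_\Omega^2\|\nabla(u-u')\|_\Omega\|f\|_{-1,\Omega},
\]
which completes the proof.
\end{proof}

\end{document}
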